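\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathcal R}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\n}{\mathbf n}
\newcommand{\m}{\mathfrak m}
\newcommand{\s}{\mathfrak s}
\newcommand{\DD}{\mathfrak D}
\newcommand{\EE}{\mathfrak E}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\pd}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\lap}{\lessapprox}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[NLKG]{Scattering for the defocusing mass sub-critical Klein--Gordon equation in the plane}
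\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long time behavior of large solutions to $u_{tt}-\Delta u+u+|u|^pu=0$ on $\R^{1+2}$.

Large data scattering is known for $p>2$ by Nakanishi, and for the mass critical power $p=2$ by Killip, Stovall and Visan. Below this power, the available results require small data. For the Schr\"odinger equation, the same barrier was crossed by Tsutsumi and Yajima. Their proof uses the conservation of mass, which has no counterpart for the real Klein--Gordon equation.

We find an absolute exponent $p_0<2$ such that, for $p_0<p<2$, every finite energy solution with compactly supported data scatters in $H^s\times H^{s-1}$ for all $s<1$. No smallness or symmetry is assumed. The proof rests on an almost conservation law for the particle number. It is derived from frequency localized interaction Morawetz estimates and a multilinear Kakeya inequality for Lipschitz curves.
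\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We consider the defocusing nonlinear Klein--Gordon equation (NLKG)
\begin{equation}\label{eq:kg}
\pd_t^2u-\Delta u+u+f(u)=0,\qquad f(u)=|u|^pu,\qquad (u,\pd_tu)(0)=(u_0,u_1),
\end{equation}
where $u:\R\times\R^d\to\R$. Its energy
\[
E=\int\frac12\big(|\pd_tu|^2+|\nabla u|^2+|u|^2\big)+\frac1{p+2}|u|^{p+2}\,dx
\]
is conserved. When $d=2$, the equation is globally well-posed in $H^1\times L^2$.

The non-relativistic limit of \eqref{eq:kg} is the nonlinear Schr\"odinger equation (NLS). Accordingly, $p=\frac4d$ is called \emph{mass critical}, and $p>\frac2d$ is called \emph{short range}. We say that $u$ \emph{scatters} in $H^s\times H^{s-1}$ if there are solutions $u_\pm$ of the linear equation with
\[
\lim_{t\to\pm\infty}\|(u-u_\pm,\pd_tu-\pd_tu_\pm)(t)\|_{H^s\times H^{s-1}}=0.
\]

\subsection{Historical background}
The large data theory starts with Morawetz and Strauss \cite{MS}. For energy sub-critical $p>\frac4d$, scattering in the energy space is due to Brenner \cite{Br} and Ginibre--Velo \cite{GV} when $d\ge3$, and to Nakanishi \cite{Na} when $d=1,2$. The mass critical case was settled by Killip, Stovall and Visan \cite{KSV} for $d=2$; see \cite{CGM} for $d\ge3$.

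For $\frac2d<p<\frac4d$, the Cauchy problem has been studied for small decaying data, beginning with Strauss \cite{St}. Hayashi and Naumkin \cite{HN} covered the whole short range for $d=1,2$, and Sasaki \cite{Sa} has recently completed the case $d=3$. For $p\le\frac2d$, scattering fails \cite{Gl}.

For NLS, Tsutsumi and Yajima \cite{TY} proved $L^2$-scattering of all solutions with finite energy and variance, throughout the short range. It is natural to ask whether large localized solutions of NLKG also scatter below the mass critical power. We know of no previous result of this kind for non-radial data when $d\ge2$.

\subsection{Main result}
\begin{thm}\label{thm:main}
Let $d=2$. There is an absolute constant $p_0\in(1,2)$ with the following property. Suppose that $p_0<p<2$, and that $(u_0,u_1)\in H^1\times L^2$ is compactly supported. Then the solution of \eqref{eq:kg} belongs to $L^{p+2}(\R\times\R^2)$. Moreover, it scatters to finite energy linear solutions in $H^s\times H^{s-1}$ for every $s<1$.
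\end{thm}
\begin{remark}
\begin{enumerate}
\item The exponent $p_0$ depends neither on the energy nor on the support. Thus the mass critical power is not the threshold for scattering of large localized solutions.
\item The gap $2-p_0$ given by the proof is very small, and we do not compute it. The full range $1<p<2$ and the dimensions $d\ge3$ are not covered.
\item As in \cite{TY}, the convergence takes place in a norm weaker than the energy norm.
\end{enumerate}
\end{remark}

\subsection{Main ideas}
\subsubsection{Main framework}
We work on the hyperboloids $\tau=\sqrt{t^2-|x|^2}$, following Klainerman \cite{Kl}. Let $H$ be the hyperboloidal energy minus the particle number. It replaces the pseudo-conformal energy of \cite{TY}. Monotonicity of the energy gives only $\int H\,d\tau/\tau<\infty$, whereas conservation of the particle number would give $H\ls\tau^{-1}$. We prove that the particle number changes by $O(H^{1+c})$ on each dyadic time interval, which is enough.

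\subsubsection{Main ingredients}
The particle number does not drift where the solution is close to a plane wave. We measure the deviation from plane waves by a \emph{collision integral}, and estimate it as follows.
\begin{enumerate}
\item Each frequency piece of $u$ carries currents whose divergence is bounded by the collision integral. Such density-flux identities are used for cubic flows by Ifrim and Tataru \cite{IT}. Since $f$ is not smooth, we construct them in physical space.
\item The currents yield bilinear and interaction Morawetz estimates, in the spirit of \cite{CKSTT,PV}. These would control the collision integral if $p$ were $2$.
\item For $p<2$, one must also exclude a large number of collisions at low amplitude. The currents are superpositions of Lipschitz curves, so we can use Guth's proof \cite{Gu} of the multilinear Kakeya inequality \cite{BCT}, together with a broad-narrow alternative as in \cite{BG}. Compare also Serre's compensated integrability \cite{Se}. This step loses a small power of $\log\tau$, which is affordable because $H\le1/\log\tau$ along a sequence of times.
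\end{enumerate}

\subsection{Organization of the paper}
Section \ref{s:pre} contains notation and basic lemmas. Section \ref{s:red} reduces the theorem to an almost conservation law. Section \ref{s:cur} constructs the currents, and Section \ref{s:st} derives spacetime estimates under a bootstrap hypothesis. Section \ref{s:close} closes the bootstrap and proves the almost conservation law.

\section{Preliminary}\label{s:pre}
\subsection{Notation}
Set $\gamma=2-p$ and
\[
a=10^{-3},\qquad\kappa=10^{-5},\qquad\ep=10^{-9},\qquad\sigma=2-\ep^2.
\]
We then choose absolute constants in the following order: $L$ large, $\Lambda$ large, $\delta$ small, and an upper bound for $\gamma$. Implicit multiplicative constants may depend on $p$ and $E$. Constants appearing as exponents are absolute.

Write $z=(t,x)$ and $\Box=\pd_t^2-\Delta$. Let $z\cdot\zeta$ be the Minkowski product, with metric $\mathsf g=\mathrm{diag}(1,-1,-1)$. The function $e^{iz\cdot\zeta}$ has \emph{frequency} $\zeta$, and $m(D)$ denotes a spacetime multiplier. Let $\HH=\{k\cdot k=1,\ k^0>0\}$, with hyperbolic distance $d(\cdot,\cdot)$. For $k\in\HH$, $|\cdot|_k$ is the Euclidean norm in the rest frame of $k$.

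Fix a radial function $\om\sim\langle z\rangle^{-L}$ of integral one, with frequencies in $\{|\zeta|\le\frac1{100}\}$ and $|\pd^\alpha\om|\ls\om$. In a given rest frame, put $\om_R=R^{-3}\om(\cdot/R)$ and
\[
\rho_R[\phi]=|\phi|^2*\om_R,\qquad\V_R[\phi]=\min_{\zeta\in\R^3}|(D-\zeta)\phi|^2*\om_R.
\]
Expanding the square shows that
\begin{equation}\label{eq:null}
\rho_R\V_R[\phi](z)\sim\iint\big|\pd_z\big(\phi(z+y)\bar\phi(z+y')\big)\big|^2\om_R(y)\om_R(y')\,dy\,dy'.
\end{equation}
A multiplier adapted to a ball of radius $\mu$ has kernel $O(\om_{1/\mu})$. Hence it is bounded on $L^q(\om_R)$ for $R\ge1/\mu$. We use this, and the resulting Bernstein inequalities, without comment.

\subsection{Hyperboloidal coordinates}
By time reflection, it suffices to consider $t\to+\infty$. After a time translation, $u$ is supported in $|x|\le t-1$. Put $\tau=\sqrt{z\cdot z}$, $\n=z/\tau\in\HH$, $w=\tau u$ and $g=\tau f(u)$. For large $\tau$,
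\[
w''+\Omega^2w=-g,\qquad\Omega=(1-\tau^{-2}\Delta_\HH)^{1/2},\qquad\tau\Omega'=\Omega^{-1}-\Omega.
\]
In this section and the next, $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\HH)$. For a function $b$ of $\Omega$, set
\[
e_\pm[b]=\tfrac12(b\Omega w,\Omega w)\pm\tfrac12(bw',w').
\]
Define
\[
K=e_+[1-\Omega^{-1}],\quad K_0=e_+[\Omega^{-1}-\Omega^{-2}],\quad P=\frac{\tau^{-p}}{p+2}\int_\HH|w|^{p+2},\quad H=K+P.
\]
The energy identity is
\begin{equation}\label{eq:mono}
\tau(e_+[1]+P)'=-\|\tau^{-1}\nabla w\|^2-pP.
\end{equation}
Since $\|\tau^{-1}\nabla w\|^2\le4K$, the Gagliardo--Nirenberg inequality on $\tau\HH$ gives
\begin{equation}\label{eq:gn}
\|u\|_{L^q(\tau\HH)}^q\ls K^{q/2-1}\quad(2\le q<\infty),\qquad\|g\|\ls K^{p/2}.
\end{equation}

Let $b=(1-\Omega^{-1})(1-\Omega^{-2})$. Differentiation gives
\[
(\tau H)'=-K_0-(p-1)P-e_-[b]+\tau(\Omega^{-1}w',g).
\]
We also have the virial identity
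\[
2e_-[b]=-(bw,w')'+(b'w,w')-(bw,g).
\]
Moreover, $|(bw,w')|+\tau|(b'w,w')|+\|bw\|^2\ls K_0$. Thus $\widetilde H=H-\frac1{2\tau}(bw,w')\sim H$ satisfies, for large $\tau$,
\begin{equation}\label{eq:heat}
(\tau\widetilde H)'\le-\tfrac12K_0-(p-1)P+C\|g\|^2+\tau(\Omega^{-1}w',g).
\end{equation}
The quantity $(\Omega^{-1}w',g)$ is the nonlinear rate of loss of the particle number $e_+[\Omega^{-1}]$.

Let $\mathcal H$ be a convolution in $\tau$ whose symbol is smooth, odd, imaginary, and equal to $i\,\mathrm{sgn}\lambda$ for $|\lambda|\ge\frac12$. It is bounded on $L^q$ for $1<q<\infty$, and its kernel decays rapidly.

\begin{lem}\label{lem:hil}
There is an operator kernel $\mathsf m(s,\Omega)$, self-adjoint and odd in $s$, such that
\[
\Omega^{-1}w'(\tau)=\mathcal Hw(\tau)+\int\mathsf m(s,\Omega(\tau))g(\tau+s)\,ds+O_{L^2}\Big(\frac1\tau\int\langle s\rangle^{-10}K(\tau+s)^{1/2}ds+\tau^{-10}\Big).
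\]
Here $w$ is cut off smoothly to times comparable to $\tau$. The operators $\Omega\mathsf m$ and $\Omega\pd_\Omega\mathsf m$ are bounded and decay rapidly in $s$.
\end{lem}
\begin{proof}
For constant $\Omega$, divide the symbol of $\Omega^{-1}\pd_\tau-\mathcal H$ by $\lambda^2-\Omega^2$. The quotient is smooth and odd, and equals $i\,\mathrm{sgn}\lambda/(\Omega(\Omega+|\lambda|))$ for $|\lambda|\ge\frac12$. This gives $\mathsf m$. In general, freeze $\Omega$ at time $\tau$ and add $(\Omega(\tau+s)^2-\Omega(\tau)^2)w$ to $g$.
\end{proof}

\subsection{Two lemmas on vector fields}
\begin{lem}[Div-curl estimate]\label{lem:dc}
For decaying fields $Z,Z'$ on $\R_t\times\R_x$,
\[
\Big|\iint Z\wedge Z'\Big|\le\int\|Z^0\|_{L^1_x}\|\dv Z'\|_{L^1_x}+\|Z'^0\|_{L^1_x}\|\dv Z\|_{L^1_x}\,dt.
\]
If $Z^0\ge0$, then $\sup_t\|Z^0\|_{L^1_x}\le\|\dv Z\|_{L^1}$.
\end{lem}
\begin{proof}
Differentiate $\iint_{x<y}Z^0(t,x)Z'^0(t,y)$ and $\int Z^0$ in time.
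\end{proof}

\begin{lem}[Trilinear estimate]\label{lem:kak}
Let $Z_1,Z_2,Z_3$ be smooth fields on $\R^3$, supported in a ball of radius $D\ge10$. Suppose that $Z_j$ makes an angle at most $\eta\le(\log D)^{-2}$ with the $j$-th coordinate vector. Then
\[
\int\prod_j\big(|Z_j|*1_{[-1,1]^3}\big)^{1/2}\ls\prod_j\|\dv Z_j\|_{L^1}^{1/2}.
\]
\end{lem}
\begin{proof}
By Smirnov's theorem \cite{Sm}, an integrable field with integrable divergence is a sum, without cancellation, of a divergence free field and a superposition of curves of total weight $\frac12\|\dv Z\|_1$. Here the first part vanishes, since it takes values in a cone and has integral zero. Extend the curves to complete $2\eta$-Lipschitz graphs, and let $\pi_j$ be their weights.

We now follow \cite{Gu}, keeping track of the constants. Let $G_j^r(z)$ be the weight of the graphs which pass within $\ell^\infty$-distance $r$ of $z$ in the plane $\{z_j=\mathrm{const}\}$. Put
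\[
\mathcal I(r)=r^{-3}\int_{|z|_\infty\le D+10r}\prod_j(G_j^r)^{1/2}.
\]
In a cube of half-side $R$ centered at $y$, the $r$-tube of a graph lies in a straight tube of radius $r+2\eta R$. If it meets the cube, the graph is counted in $G_j^{r'}(y)$, where $r'=R+r+2\eta R$. Apply the Loomis--Whitney inequality, whose constant is one, and average in $y$. This gives
\[
\mathcal I(r)\le\Big(\frac{(r+2\eta R)r'}{rR}\Big)^3\mathcal I(r').
\]
For $R=r\eta^{-1/2}$, the factor is $1+O(\eta^{1/2})$. After $O(\log D)$ steps we have $r\ge D$, and then $\mathcal I(r)\ls\prod|\pi_j|^{1/2}$.
\end{proof}

\section{A scattering criterion and the main reduction}\label{s:red}
\subsection{Scattering criterion}
\begin{prop}\label{prop:crit}
If $\int^\infty(K_0+P+\|g\|^2)\,d\tau<\infty$, then the conclusions of Theorem \ref{thm:main} hold forward in time.
\end{prop}
\begin{proof}
The assumption gives $u\in L^{p+2}\cap L^{2p+2}$ in spacetime. Let $Z=\Omega^{1/2}w+i\Omega^{-1/2}w'$ and $B=1-e^{\lambda\Delta_\HH}$. Then
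\[
(BZ,Z)'=-2(B\Omega^{-1}w',g)+O(K_0/\tau).
\]
The operators $B$ and $\mathcal H$ are bounded on $L^{p+2}$. By Lemma \ref{lem:hil}, the right side has an integrable majorant independent of $\lambda$. Hence $\sup_\tau\|BZ\|\to0$ as $\lambda\to0$.

For fixed $\lambda$, the derivative of $e^{i\tau}e^{\lambda\Delta_\HH}Z$ is $O(\tau^{-2}+\tau^{-\frac p{p+2}}P^{\frac{p+1}{p+2}})$ in $L^2$. This is integrable because $p>1$. Therefore
\[
w=\re(e^{-i\tau}Z_\infty)+o_{L^2}(1),\qquad Z_\infty\in L^2(\HH).
\]

Given $\eta>0$, approximate $Z_\infty$ within $\eta$ by $Z_\eta\in C_c^\infty(\HH)$. By stationary phase, there is a Schwartz linear solution
\[
v_\eta=\tau^{-1}\re(e^{-i\tau}Z_\eta(\n))+o_{L^2_x}(1).
\]
Since $\tau\le t$, the Ces\`aro means of $\|(u-v_\eta)(t)\|_{L^2}^2$ are eventually $O(\eta^2)$. Testing the equation for $u-v_\eta$ against $\langle\nabla\rangle^{-2}(u-v_\eta)$ gives the same bound for $\|\pd_t(u-v_\eta)\|_{H^{-1}}^2$.

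Schwartz linear solutions belong to $L^{p+2}_{t,x}$. So the profile of $u$, obtained by undoing the linear flow, has a weak limit in $H^1\times L^2$. By the previous paragraph, it converges strongly in $L^2\times H^{-1}$ along a sequence of times, and hence in $H^{1/2}\times H^{-1/2}$.

Finally, the square of its $H^{1/2}\times H^{-1/2}$ norm has derivative $-2\int f(u)\langle\nabla\rangle^{-1}u_t\,dx$. This is integrable, by the constant coefficient case of Lemma \ref{lem:hil} in the variable $t$. Thus the norm converges, and so does the profile. Interpolation with the energy bound completes the proof.
\end{proof}

\subsection{Reduction to an almost conservation law}
Fix a smooth increasing function $\chi_0$ which vanishes on $(-\infty,1]$ and equals one on $[2,\infty)$.
\begin{prop}[Almost conservation of the particle number]\label{prop:main}
Let $T$ be large and $I=[\tau_1,\tau_2]\subset[T,2T]$. Suppose that
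\[
\sup_IH\le h,\qquad T^{-1}\le h\le(\log T)^{-1/2}.
\]
Let $\chi(\tau)=\beta(\tau/T)\chi_0(h^\ep(\tau-\tau_1))\chi_0(h^\ep(\tau_2-\tau))$, where $\beta$ is a fixed smooth function. Then
\[
\int_I\|g\|^2d\tau\ls h^{1-3\ep},\qquad\Big|\int\chi\,(\Omega^{-1}w',g)\,d\tau\Big|\ls h^{1+\ep}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:main}]
We first compare nearby times. We have $|K'|\ls K/\tau+K^{(p+1)/2}$. If $K\le h$ between $\tau$ and $\tau+s$, then
\[
\big\|\Omega\big(w(\tau+s)-\cos s\,w(\tau)-\sin s\,\Omega^{-1}w'(\tau)\big)\big\|\ls\langle s\rangle h^{1/2}.
\]
Together with Sobolev's inequality, this gives
\begin{equation}\label{eq:short}
H(\tau')\ls\int_{\tau''}^{\tau''+1}H+h^{1.1},\qquad|\tau'-\tau''|\le10h^{-\ep},
\end{equation}
provided that $K\le h$ at the times involved.

Next, $K\le\|\tau^{-1}\nabla w\|^2-e_-[1-\Omega^{-2}]$. By \eqref{eq:mono}, the virial identity and $\|g\|\ls\|\tau^{-1}\nabla w\|^p$, we get $\int H\,d\tau/\tau<\infty$. Put $H^*(\tau)=\sup_{[\tau,\tau+1]}H$. By \eqref{eq:short}, there are arbitrarily large $T_0$ with $H^*(T_0)\le1/\log T_0$.

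Fix a large $\lambda$. Suppose that $\tau_2\le2\lambda\tau_1$ and $H\le h$ on $[\tau_1,\tau_2]$, where $\tau_1^{-1}\le h\le(\log\tau_2)^{-1/2}$. Integrate \eqref{eq:heat} against $\chi$ with $\beta=1$. Apply Proposition \ref{prop:main} after a smooth partition in $\log\tau$, and use \eqref{eq:short} at both ends. This gives
\[
H(\tau_2)\le C\frac{\tau_1}{\tau_2}H^*(\tau_1)+C_\lambda h^{1+\ep},
\]
with $C$ independent of $\lambda$.

Take $T_0$ large, and set $T_n=\lambda^nT_0$ and $h_n=\max(H^*(T_n),T_n^{-1})$. A continuity argument gives $H\ls h_n$ on $[T_n,T_{n+1}+1]$, and $h_{n+1}\le2C\lambda^{-1}h_n$. For large $\lambda$, it follows that $H=O(\tau^{-1+\ep/2})$.

We can now sum Proposition \ref{prop:main} over a smooth partition of $[T_0,\infty)$, since $(1-\frac\ep2)(1+\ep)>1$. Then \eqref{eq:heat} gives the hypothesis of Proposition \ref{prop:crit}.
\end{proof}

The rest of the paper proves Proposition \ref{prop:main}.

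\section{Frequency localized conservation laws}\label{s:cur}
\subsection{Basic settings}
Continue $w$ outside $I$ by the linear equation, and multiply it by a smooth function of $\tau/T$ which equals one for $\tau\in[T/4,5T]$. We keep the names $w$ and $u$. Then $u$ is supported in $|z|\ls T^2$, and for $T/4\le\tau\le5T$,
\[
(\Box+1)u=-1_If(u),\qquad K\ls h.
\]

Let $\{k_j\}$ be a maximal $\delta$-separated subset of $\HH$. For $\theta$ in this net, define
\[
\RR=\{T/2\le\tau\le3T,\ d(\n,\theta)\le2\delta\},\qquad\RR^*=\{T/3\le\tau\le4T,\ d(\n,\theta)\le4\delta\}.
\]
We work in the rest frame of $\theta$, and write $N_k=k\cdot\theta$ and $N_j=N_{k_j}$.

We adopt three conventions.
\begin{enumerate}
\item Every bound for an integral over $\RR$ or $\RR^*$ carries an unwritten factor $q_\theta\ge T^{-10}$, where $\sum_\theta q_\theta\ls1$. The sum is over the $O(T)$ regions meeting the support of $u$. Each deduction below is at least linear in these factors. Enlarging a region in $\n$ replaces $q_\theta$ by a sum over its neighbors.
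\item All kernels live at distances at most $T^{-\ep}$ times the width of the regions concerned. Since $L$ is large, their tails give errors $O(T^{-100})$, which we omit.
\item $X\lap Y$ means $X\ls(NR/h)^{1000\ep^2}Y$, where $N$ and $R$ are the largest frequency and length under discussion. In particular, $(\log T)^{C\gamma}\lap1$.
\end{enumerate}

Let $\vartheta(\zeta)$ be a smooth function of $\zeta\cdot\zeta$ on the forward cone. We take it equal to one for $|\zeta\cdot\zeta-1|\le\delta/2$, and supported where $|\zeta\cdot\zeta-1|\le\delta$.

A \emph{cell} is a pair $c=(k,\mu)$ with $k\in\HH$ and $\mu\le\Lambda^4\delta$. Its window $m_c$ is supported in $|\zeta-k|_k\le\mu$ and equals one on half of this ball. Taking a high power of a bump function, we arrange that $|\pd m_c|\ls\mu^{-1}m_c^{1-\ep^3}$. In the frame of $k$, set
\[
u_c=m_c\vartheta(D)u,\quad F_c=(\Box+1)u_c,\quad\om_c=\om_{1/\min(\mu,\delta)},\quad A_c=|u_c|*\om_c.
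\]
Two cells are \emph{separated} if their centers have distance at least $\frac\Lambda4\max(\mu,\mu')$. Only three types of cells occur:
\begin{itemize}
\item[(i)] $N_k\le10$ and $\mu\ge T^{-1/2+\ep}$;
\item[(ii)] $N_k\le T^{1/10}$ and $\mu\ge T^{-1/10}$;
\item[(iii)] $k=k_j$, $\mu\ge\delta$ and $N_j\le T^{2/3}$.
\end{itemize}

Take a conic partition of unity $\{\chi_j\}$ subordinate to the $2\delta$-balls about the $k_j$. Put $R_0=\Lambda^5\delta$, let $\om_j$ be $\om_{1/\delta}$ in the frame of $k_j$, and set
\[
u_j=\chi_j\vartheta(D)u,\quad A_j=|u_j|*\om_j,\quad\psi_j=\sum_{d(k_i,k_j)\le R_0}u_i,\quad F_j=(\Box+1)\psi_j.
\]
We identify $j$ with the cell $(k_j,10\delta)$, which dominates $u_j$. The index $j$ is in the \emph{bulk} if $d(k_j,\theta)\le3R_0$. Let $\psi_*$ be the sum of the bulk pieces $u_j$. The construction in Section \ref{ss:coh}, and the estimates in Section \ref{s:st} for bulk $\psi_j$, also apply to $\psi_*$.

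With sums over $N_j\le T^{5/8}$, write
\[
\psi=\sum u_j,\qquad v=2\re\psi,\qquad r=u-v,\qquad\Sigma=\sum A_j.
\]

\begin{lem}\label{lem:size}
The following estimates hold on $\RR^*$.
\begin{enumerate}
\item The integral of $|\psi_j|^2$ or $|u_c|^2$ over a plane orthogonal to the center $k$ is $O(N_k^{-1})$, uniformly in $\theta$. Hence $\rho_R\ls N_k^{-1}R^{-2}$.
\item Let $J$ be a $\tau$-interval with $|J|\ge N/\mu$. Sum over a $\mu$-net of cells of size $\mu$ with $N_k\sim N$. Then
\[
\sum_c\int_{\tau\in J,\ d(\n,k)\ge10\mu}|u_c|^2\ls|J|\,h\,\mu^{-2}N^{-2}.
\]
The sum of $A_c^2$ over the cells with $d(\n,k)\ge10\mu$ is pointwise $O(h/N)$.
\item In the bulk, $A_j\ls h^{1/3}$. Also $\Sigma\ls\log T$, and $\int|r|^2\ls\int|1_If(u)|^2+h$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathcal T$ be the stress-energy tensor with potential $1_I|u|^{p+2}/(p+2)$. After a cutoff to $\RR^*$, the current $\mathcal T(\cdot,\n)$ has divergence of mass $O(1)$. Its flux through any spacelike plane is therefore $O(1)$. Write $\theta=\frac12(e^{d}Y+e^{-d}\underline Y)$, where $d=d(k,\theta)$ and $Y,\underline Y$ are null with $Y\cdot k=\underline Y\cdot k=1$. Then $\mathcal T(k,\n)\gtrsim N_k|Yu|^2$. Since $Y$ is elliptic near $k$, this proves (1).

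The derivatives tangent to the hyperboloids have $L^2$ norm $O(h^{1/2})$ on each of them. On the phase space region in (2), they form an elliptic system of size $\gtrsim\mu N$. Inverting it leaves an error of size $O(T^{-1}\mu^{-2}N^{-1})$ times $u$, which is acceptable. This proves the integral bound. Taking $|J|=N/\mu$ gives the pointwise bound.

The first claim of (3) follows from \eqref{eq:gn} and Bernstein's inequality. The second follows from (2), as there are $O(N)$ indices with $N_j\sim N$. For the third, invert $\Box+1$ where $|\zeta\cdot\zeta-1|\ge\delta/4$, and use the ellipticity above where $|\zeta|\gtrsim T^{5/8}$.
\end{proof}

We also record an elementary splitting. Cover the part of $\HH$ in the spectrum of $\psi_j$ by cells $b$ of size $\nu$, and put
\[
\mathcal B_\nu=\max_{b,b'\text{ separated}}\min(A_b,A_{b'})+|F_j|*\om_{1/\nu}.
\]
At a given point, let $\psi'$ be the smooth projection of $\psi_j$ to the $\Lambda\nu$-ball about the cell with the largest $A_b$. The remainder consists of separated cells and of a part at distance $\gtrsim\nu$ from $\HH$. Thus, at that point,
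\begin{equation}\label{eq:split}
|\psi'|*\om_j\ls|\psi_j|*\om_{1/\nu},\qquad|\psi_j-\psi'|*\om_j\ls\nu^{-7}\mathcal B_\nu.
\end{equation}

\subsection{The coherence length}\label{ss:coh}
Work in the frame of $k_j$. Call a ball \emph{coherent} if there are $\alpha\in\mathbb C$, and $\zeta$ in the convex hull of the spectrum of $\psi_j$, such that
\[
|\psi_j-\alpha e^{iz\cdot\zeta}|\le|\alpha|/2\ \text{ on the ball},\qquad\int|(D-\zeta)\psi_j|^2dx\le|\alpha|^2\ \text{ on each of its time slices}.
\]
Sub-balls of a coherent ball are coherent. Hence the largest radius $\ell_0(z)$ of a coherent ball centered at $z$ is $1$-Lipschitz. Put
\[
\ell=\max\Big(1,\min\big(\ell_0,\ \mathrm{dist}(z,\{\tau\in\pd I\}),\ (T/N_j)^{1/\sigma}\big)\Big).
\]

On $\{\ell\ge10\}$, patch the frequencies $\zeta$ by a Whitney partition of unity. Frequencies of overlapping balls differ by $O(1/\ell)$. We obtain a field $\xi(z)$ with $|\pd\xi|\ls\ell^{-2}$, which we extend with values in the same convex hull. Define
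\[
\Delta_y(z)=|\psi_j(z+y)-e^{iy\cdot\xi(z)}\psi_j(z)|,\qquad\E_\mu=\int\Delta_y\,\om_{1/\mu}(y)\,dy+\frac{|\psi_j|}{1+\mu\ell}.
\]
For a multiplier $m$ adapted to a $\mu$-ball, we have $m(D)\psi_j=m(\xi)\psi_j+O(\E_\mu)$.

\begin{lem}\label{lem:coh}
There is a function $\s_j\ge|\psi_j|^{2p}\ell^{-\sigma}$ whose integral over each Whitney ball is comparable to that of $|\psi_j|^{2p}\ell^{-\sigma}$, and which satisfies
\begin{gather}
(|\psi_j(z)|+|\psi_j(z+y)|)^{2p-\sigma}\Delta_y(z)^\sigma\ls\langle y\rangle^2(\s_j(z)+\s_j(z+y)),\label{eq:coh1}\\
(|\psi_j|+\E_\mu)^{2p-\sigma}\E_\mu^\sigma\ls\mu^{-2}(\s_j+\s_j*\om_{1/\mu}),\qquad|\psi_j|^{2p+2}\ls N_j^{-1}\s_j.\label{eq:coh2}
\end{gather}
\end{lem}
\begin{proof}
Take $\s_j=|\psi_j|^{2p-\sigma}G^\sigma$. Here $G=|\psi_j|$ where $\ell\le100$. Elsewhere, $G$ is $|\psi_j|/\ell$ plus the maximal function of $|(D-\xi)\psi_j|$ over radii at most $\ell/2$. By coherence and the maximal theorem, the mean of $G^2$ on a Whitney ball is $O(|\alpha|^2\ell^{-2})$.

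For $\ell>100$ and $|y|\le\ell/10$, the pointwise Sobolev inequality \cite{Ha} gives $\Delta_y\ls\langle y\rangle(G(z)+G(z+y))$. In the other cases $\ell\ls\langle y\rangle$ at both points, and \eqref{eq:coh1} is immediate. Jensen's inequality gives the first part of \eqref{eq:coh2}. The second follows from $|\psi_j|^2\ls N_j^{-1}\ell^{-2}$, which is a consequence of Lemma \ref{lem:size}(1).
\end{proof}

Put $A_j^*=|\psi_j|*\om_j$, $d_j=\E_\delta$ and $D_j=(A_j^*d_j)*\om_j^{10}$. Then $D_j\ls(A_j^*)^2$, and $\int D_j^p\ls\int\s_j$ by \eqref{eq:coh2}. Finally, set
\[
\DD=\sum_{i,j\text{ separated}}A_iA_j,\qquad\EE=\DD+\sup_jD_j,\qquad B_j=\sum_{d(k_i,k_j)\le3\Lambda^4\delta}A_i.
\]
The collision integral mentioned in the introduction is $\int(\DD^p+\sum_j\s_j)$.

\subsection{Non-resonant interactions}
The first harmonic of $\alpha\mapsto f(2\re\alpha)$ is $f_1(\alpha)=c_1|\alpha|^p\alpha$, with $c_1>0$. Put $\tilde f(\alpha)=f(2\re\alpha)-f_1(\alpha)$. Let $(\Phi,\Phi_1)$ be either $(f(2\re\cdot),f_1)$ or $(\tilde f,0)$.

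\begin{lem}\label{lem:far}
For $N_j\le2T^{3/5}$, there are functions $e_j$ such that
\[
\int1_I(\Phi(\psi)-\Phi_1(\psi_j))\bar\varphi=\int e_j\bar\varphi
\]
whenever $\varphi$ has frequencies in $|\zeta-k_j|_{k_j}\le2\Lambda^4\delta$. For any set $\mathcal J$ of such indices,
\begin{equation}\label{eq:far1}
\sum_{\mathcal J}B_j|e_j|\lap\DD\,\EE^{p-1}+\sum_{\mathcal J}D_j^p.
\end{equation}
Moreover, there is a function $e$, independent of $j$, with
\begin{equation}\label{eq:far2}
|e_j|+|e|\lap\Sigma\,\EE^{p-1},\qquad|e_j-e|\ls\Sigma^p\sum_{d(k_i,k_j)\le3R_0}A_i.
\end{equation}
\end{lem}
\begin{proof}
We use the following freezing procedure. In the frame of $k_i$, write $1=\int\phi(z-z_0)\,dz_0$, where $\phi$ is Schwartz with frequencies in a $\delta$-ball. In the piece centered at $z_0$, replace $1_I$ by $1_I(z_0)$, and replace $\psi_i(z_0+y)$ by the plane wave $\psi_i(z_0)e^{iy\cdot\xi(z_0)}$. By Bernstein's inequality, this changes any $m(D)\psi_i$ by $O(\langle y\rangle^Ld_i(z_0))$. The change of $1_I$ has the same effect, since it requires $\langle y\rangle\ge\ell(z_0)$. A frozen term which is orthogonal to $\varphi$ may be subtracted.

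Let $\psi_j^\circ$ and $A_j^\circ$ be the sums of $u_i$ and $A_i$ over $d(k_i,k_j)\le R_0/10$, and let $S_j=\Sigma-A_j^\circ$. Write
\[
\Phi(\psi)-\Phi_1(\psi_j)=\tilde f(\psi_j)+\Phi'(\psi_j^\circ)(\psi-\psi_j)+\sum_{d(k_i,k_j)>R_0}\mathsf q\,u_i,
\]
where $\mathsf q=\int_0^1\Phi'(\psi_j+s(\psi-\psi_j))\,ds-\Phi'(\psi_j^\circ)$.

$\bullet$ \textbf{The first term.} Expand $\tilde f\in C^{2,p-1}$ to second order about the plane wave. The Taylor polynomial has frequencies $n\xi+O(R_0)$ with $n\ne1$, so it is orthogonal to $\varphi$. The remainder is $O(\langle y\rangle^{3L}d_j^{p+1})$. After multiplication by $B_j$, this contributes $O(D_j^p)$.

$\bullet$ \textbf{The second term.} Freeze $\psi_j^\circ$. The result vanishes unless $|\xi-k_j|\le R_0/5$. Its frequencies are $2n\xi\pm\zeta'+O(\delta)$, with $\zeta'$ in the spectrum of $\psi-\psi_j$. They miss the spectrum of $\varphi$. Indeed, for $n=0,1$ a match would force $\zeta'$ to lie within $R_0/2$ of $k_j$. For other $n$, it would force $|\zeta'\cdot\zeta'-1|\gtrsim1$. We subtract the frozen term when $d_j\le A_j^\circ$. The error is then
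\[
O\big((A_j^\circ)^{p-1}\min(d_j,A_j^\circ)|\psi-\psi_j|\big).
\]
Since $\sum_jA_j^\circ|\psi-\psi_j|\ls\DD$, this is acceptable.

$\bullet$ \textbf{The third term.} In the arguments of $\mathsf q$, keep only the pieces within $R_0/10$ of $k_i$. This changes $\mathsf q$ by $O(\Sigma^{p-1}\min(S_i,S_j))$. If $k_i$ is within $R_0/20$ of the largest piece, then $\Sigma S_i\ls\DD$, and likewise for $j$. The pieces farther from the largest one have sum $O(\DD/\Sigma)$. Hence
\[
\sum_{d(k_i,k_j)>R_0}B_jA_i\Sigma^{p-1}\min(S_i,S_j)\ls\Sigma^\gamma\DD^p.
\]
The modified term depends only on $\psi_i$, and we freeze it when $d_i\le A_i^\circ$. The result vanishes unless $\chi_i(\xi)\neq0$. Its frequencies $n\xi+O(\delta)$ then miss the spectrum of $\varphi$. The error is $O(A_i^\circ D_i^{p-1})$.

Summing these errors gives \eqref{eq:far1} and the bound for $|e_j|$. Define $e$ by the same procedure with $\psi_j=\psi_j^\circ=0$. The terms subtracted for $d(k_i,k_j)\ge2R_0$ are the same in $e$ and $e_j$. This gives \eqref{eq:far2}.
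\end{proof}

\subsection{The currents}
For a complex function $\phi$, put
\[
J^\alpha[\phi]=\im(\bar\phi\,\pd^\alpha\phi),\qquad T^{\alpha\beta}[\phi]=\re(\pd^\alpha\phi\,\pd^\beta\bar\phi)-\tfrac14\mathsf g^{\alpha\beta}\Box|\phi|^2.
\]
With $F=(\Box+1)\phi$, we have
\begin{equation}\label{eq:div}
\pd_\alpha J^\alpha=\im(\bar\phi F),\qquad\pd_\alpha T^{\alpha\beta}=\tfrac12\re(F\pd^\beta\bar\phi-\bar\phi\,\pd^\beta F).
\end{equation}

Let $c=(k,\mu)$ have $N_k\le T^{3/5}$, and let $k_j$ be the nearest net point. We work in the frame of $k$. Write $m=m_c(\xi)$ and $\Pi=\frac{c_1p}{2(p+2)}1_I|\psi_j|^{p+2}$, and fix a small $\eta>0$.

\begin{lem}\label{lem:cur}
There are fields $\Gamma^\alpha$ and $\Gamma^{\alpha\beta}$, supported on a set where
\begin{equation}\label{eq:good}
|u_c-m\psi_j|+\mu^{-1}|(D-\xi)u_c|\ls\eta\,m^{1+\ep^3}|\psi_j|,\qquad|\psi_j|^p\le\eta\mu^2m^{\ep^3}.
\end{equation}
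On this set,
\begin{equation}\label{eq:gam}
|\Gamma^\alpha|\ls\mu^{-1}\Pi m^{2-\ep^3},\qquad\Gamma^{\alpha\beta}=\Gamma^\alpha\xi^\beta-\mathsf g^{\alpha\beta}\Pi m^2+O(\eta\Pi m^2).
\end{equation}
Put $J_c=(J[u_c]+\Gamma)*\om_c$, $T_c=(T[u_c]+\Gamma)*\om_c$, and
\[
S_c=|\dv J_c|+|\pd_\alpha T_c^{\alpha0}|+\mu^{-1}\sum_{l=1,2}|\pd_\alpha T_c^{\alpha l}|+\mu^{-2}(1_I\s_j)*\om_c.
\]
Then $S_c$ is negligible unless $\mathrm{dist}(\tau,I)\le T/10$, and
\begin{equation}\label{eq:src}
S_c\ls\mu^{-2}\s_j*\om_c+(|\psi_j|^{p+1}*\om_c)(|F_j|*\om_c)*\om_c+S_c'.
\end{equation}
Here $S_c'$ is a finite sum of terms
\[
\Big|\im\Big(\overline{m_1(D)\psi_j}\;m_2\vartheta(D)\big(e_j+1_I(f(u)-f(v))\big)\Big)*\om_c\Big|,
\]
with $m_1,m_2$ adapted to $c$.
\end{lem}
\begin{proof}
By \eqref{eq:div}, we must consider
\[
\im\big(\overline{m_1(D)\psi_j}\,m_2(D)G+\overline{m_2(D)\psi_j}\,m_1(D)G\big),\qquad G=\vartheta(D)(1_If(u)),
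\]
where $m_1=m_c$, and $m_2$ is $m_c$ or $\mu^{-1}(\zeta-k)^\beta m_c$.

By Lemma \ref{lem:far}, replacing $f(u)$ by $f_1(\psi_j)$ costs $S_c'$. We may then drop $\vartheta$. Indeed, after convolution with $\om_c$, the difference only involves frequencies of $\psi_j$ at distance $\gtrsim\delta$ from $\HH$. This gives the second term of \eqref{eq:src}. Thus we may take $G=V\psi_j$ with $V=1_I|\psi_j|^p$, up to the factor $c_1$.

Write $m_i(D)\phi=\int\check m_i(y)\phi(\cdot+y)\,dy$. The terms $Vm_i(D)\psi_j$ cancel, leaving the commutators
\[
\int\check m_i(y)(V(z+y)-V(z))\psi_j(z+y)\,dy.
\]
Put $\Pi_0=\frac p{p+2}V|\psi_j|^2$. For $\langle y\rangle\le\ell/10$, Taylor's formula gives
\[
(V(z+y)-V(z))\psi_j(z+y)\bar\psi_j(z)=e^{iy\cdot\xi}(\Pi_0(z+y)-\Pi_0(z))+O(|\psi_j|^p\Delta_y^2).
\]
For $\langle y\rangle\gtrsim\ell$, the left side is $O(\langle y\rangle^2(\s_j(z)+\s_j(z+y)))$. By Lemma \ref{lem:coh}, up to errors bounded by the first term of \eqref{eq:src}, we are left with
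\[
\int b(z,y)(\Pi_0(z+y)-\Pi_0(z))\,dy.
\]
Here
\[
b=\phi_0(\langle y\rangle/\ell)\im\big(e^{iy\cdot\xi}(m_1(\xi)\check m_2+m_2(\xi)\check m_1)\big),
\]
and $\phi_0$ is a cutoff to $[0,\frac1{10}]$. Since $|\pd\xi|\ls\ell^{-2}$ and $|\pd\ell|\le1$, this integral equals $\dv\Gamma_0+O(\mu^{-2}\ell^{-2}\Pi_0)$, where
\[
\Gamma_0=\int\!\!\int_0^1b(z,y)\,y\,\Pi_0(z+sy)\,ds\,dy=-\Pi_0\,\pd_\zeta(m_1m_2)(\xi)+O(\mu^{-1}\Pi_0m\,\mathsf e)
\]
and $\mathsf e=\min(1,\E_\mu/|\psi_j|)$.

We keep this flux only where $\mathsf e\le\eta m^{1+\ep^3}$ and $|\psi_j|^p\le\eta\mu^2m^{\ep^3}$. Elsewhere,
\[
\mu|\Gamma_0|\ls\Pi_0\mathsf e^\sigma+\mu^{-2}|\psi_j|^{2p+2}.
\]
After convolution with $\om_c$, the divergence of the discarded part is acceptable by \eqref{eq:coh2}. Restoring the constants gives \eqref{eq:good} and \eqref{eq:gam}.
\end{proof}

By \eqref{eq:good} and \eqref{eq:gam}, $J_c$ takes values in a narrow cone:
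\begin{equation}\label{eq:cone}
|J_c-(|u_c|^2*\om_c)k|_k\le C\mu\,|u_c|^2*\om_c,
\end{equation}
where $C$ depends only on $L$. For $N_k>T^{3/5}$, we simply put $S_c=|u_c|^2*\om_c$ and $J_c=S_ck$.

\subsection{The bootstrap framework}
Put $\m=h^{1-3\ep}$ and $\m'=h^{1-11\ep/4}$. Our bootstrap hypothesis is the following. It is assumed on each $\RR^*$, with factors satisfying $\sum q_\theta\le1$.
\begin{itemize}
\item[(B1)] $\int|1_If(u)|^2\le\m$.
\item[(B2)] For cells of type (i), $S_c\le\mu^{-2}\mathfrak S_\mu$, where $\mathfrak S_\mu$ depends only on the size and $\int\mathfrak S_\mu\le\m$.
\item[(B3)] For cells of type (ii), $\int S_c\le(N_k/\mu)^{10}$.
\item[(B4)] For cells of type (iii) of a given size, $\sum_{N_k\sim N}\int S_c\le\m N^{-a}$.
\end{itemize}

These bounds hold when $I$ is a point, and we increase $\tau_2$ in steps of length $T^{-1000}$. One step changes each $u_c$ and $F_c$ by a negligible amount. The conclusions of Lemmas \ref{lem:l4} and \ref{lem:level} below concern only these functions. So they persist after one step, as does (B1), up to a constant factor. From these conclusions alone, we will recover (B1)--(B4) with a gain of a power of $h$. This closes the induction.

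\section{Spacetime estimates}\label{s:st}
\subsection{Bilinear and interaction Morawetz estimates}
A \emph{tube} $\Theta$ for the cell $c=(k,\mu)$ is $\RR$, possibly restricted by conditions $d(\n,k)\le C\mu$ or $d(\n,k)\ge C\mu$. It has a cutoff $\chi$, supported in a slight enlargement $\Theta^*$, with
\begin{equation}\label{eq:cut}
|k^\alpha\pd_\alpha\chi|+\mu|\pd\chi|_k+|\pd^2\chi|_k\ls N_k/T.
\end{equation}
Put
\[
M=M(c,\Theta)=\int_{\Theta^*}\Big(S_c+\frac{N_k}T|u_c|^2\Big).
\]
By \eqref{eq:cone} and \eqref{eq:cut}, $\|\dv(\chi J_c)\|_1\ls M$.

\begin{lem}[Bilinear estimate]\label{lem:bil}
If $c$ and $c'$ are separated, then
\[
\int_{\Theta\cap\Theta'}\rho_R[u_c]\,\rho_{R'}[u_{c'}]\ls\frac{MM'}{\max(R,R')\sinh d(k,k')},\qquad R\ge1/\mu,\quad R'\ge1/\mu'.
\]
The same holds after translating either factor by a distance smaller than the width of its tube.
\end{lem}
\begin{proof}
Let $X$ be the unit spacelike vector orthogonal to $k$ and $k'$. Mollify $\chi J_c$ and $\chi'J_{c'}$, and integrate them along $X$. By \eqref{eq:cone}, the wedge product of the resulting plane fields has a sign. Its size is at least a constant times $\sinh d(k,k')$ times the product of the projected densities. Apply Lemma \ref{lem:dc}. Finally, $\rho_R$ is essentially constant on segments of length $R$ in the direction $X$.
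\end{proof}

\begin{lem}[Interaction Morawetz estimate]\label{lem:mor}
Let $N_k\le T^{3/5}$ and $1/\mu\le R\le(T/N_k)^{1/\sigma}$. Then
\begin{equation}\label{eq:mor1}
\int_\Theta\rho_R\V_R[u_c]\ls\frac\mu R\Big(M^2+\min(M,N_k^{-1})\int_{\Theta^*}|F_c|^2\Big).
\end{equation}
For the cell $c=(\theta,\Lambda\delta)$,
\begin{equation}\label{eq:mor2}
\int_\RR\rho_R\V_R[u_c]\ls R^{-1}h^{1/2-\ep^2}.
\end{equation}
\end{lem}
\begin{proof}
Work in the frame of $k$. Up to negligible errors, we may assume that $\chi$ has frequencies $\ll\mu$. Put $\phi=\chi u_c$. Let $[\,\cdot\,]$ denote convolution with $\om_c*\om_R$, followed by integration in $x_2$. For $\alpha,\beta\in\{0,1\}$, define
\[
n=[|\phi|^2],\qquad G^{\alpha\beta}=[\re\pd^\alpha\phi\,\pd^\beta\bar\phi],\qquad\mathsf T=[T[\phi]+\chi^2\Gamma].
\]
Also put $n_F=[|(\Box+1)\phi|^2]$ and $n_\psi=[\chi^21_I|\psi_j|^{2p+2}]$.

By \eqref{eq:div} and \eqref{eq:cut}, the fields $\mathsf T^{\cdot0}$ and $\mathsf T^{\cdot1}$ have divergences of mass $O(M)$ and $O(\mu M)$. For the terms $\Gamma\pd\chi^2$, we have used $N_kT^{-1}\Pi\ls1_I\s_j$. The densities of these fields are $O(n)$ and $O(\mu n)$, and $\sup_t\int n\,dx_1\ls M$. Lemma \ref{lem:dc} gives
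\begin{equation}\label{eq:det}
\int\det\mathsf T\ls\mu M^2.
\end{equation}
We now bound the left side from below.

$\bullet$ \textbf{The linear part.} We have
\[
\det[T[\phi]]=\det G+\tfrac14\Box n\,(G^{00}-G^{11})-\tfrac1{16}(\Box n)^2.
\]
At each $(t,x_1)$, there is $X_1=\pd_1+\mathsf v\pd_t$ with $\mathsf v=O(\mu)$ such that $\det G\sim n[|X_1\phi|^2]$.

Let $\varphi=e^{-it}\phi$. Let $\mathsf S_l$ be the largest first derivative of a form $B=[\pd^\alpha\varphi\,\overline{\pd^\beta\varphi}]$, over multi-indices with $|\alpha|+|\beta|=l$. By Bernstein's inequality, $|X_1B|\le C(C\mu)^l\sqrt{\det G}$. The equation $2i\varphi_t+\Box\varphi=e^{-it}(\Box+1)\phi$ gives
\[
|\pd_tB|\le2\mathsf S_{l+1}+(C\mu)^l\sqrt{nn_F}.
\]
Therefore
\[
\mathsf S_l\le C(C\mu)^l\big(\sqrt{\det G}+\sqrt{nn_F}\big)+5\mathsf S_{l+1}.
\]
Since $\mathsf S_l\ls(C\mu)^ln$ and $\mu$ is small, iteration removes the last term. In particular,
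\[
|\pd n|\le C\big(\sqrt{\det G}+\sqrt{nn_F}\big),\qquad|n_t|+|\pd(G^{00}-G^{11}-n)|\le C\big(\mu\sqrt{\det G}+\sqrt{nn_F}\big).
\]
Also $\|\Box n\|_2\le C\mu\|\pd n\|_2$ and $\int n\Box n\ge-\int n_t^2$. Integrating by parts, we obtain
\[
\int\det[T[\phi]]\ge\tfrac12\int\det G-C\int nn_F.
\]

$\bullet$ \textbf{The pressure.} Let $Q$ be the quadratic form given by the cofactor matrix of $G$. The term $-\mathsf g\Pi m^2$ in \eqref{eq:gam} contributes at least $\frac12n[\chi^2\Pi m^2]$. This is where the defocusing sign enters. It absorbs the $O(\eta)$ term in \eqref{eq:gam}.

The term $\Gamma^\alpha\xi^\beta$ contributes at most $Cn^{1/2}[\chi^2|\Gamma^\alpha|Q(\xi)^{1/2}]$. By \eqref{eq:good} and \eqref{eq:cut},
\[
\chi m|\psi_j|Q(\xi)^{1/2}\ls Q(D\phi)^{1/2}+n^{1/2}\big(\eta\mu\chi m^{1+\ep^3}+|\pd\chi|\big)|\psi_j|.
\]
Note that $[Q(D\phi)]=2\det G$. Apart from the $\pd\chi$ term, the contribution is therefore
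\[
O\big(\mu^{-1}\sqrt{nn_\psi\det G}+\eta\,n[\chi^2\Pi m^2]\big).
\]
The $\pd\chi$ term integrates to $O(M\sup n)$. The remaining terms of $\det\mathsf T$ are $O(\mu^{-1}|\Box n|\sqrt{nn_\psi}+\mu^{-1}nn_\psi)$.

Finally, $\sup n\ls\mu\min(M,N_k^{-1})$ and $\int n_\psi\ls\mu^2M$. Thus \eqref{eq:det} bounds $\int\det G$ by $R$ times the right side of \eqref{eq:mor1}.

$\bullet$ \textbf{Proof of \eqref{eq:mor1}.} Repeat the argument with $x_1$ and $x_2$ exchanged. On the cell, the symbols of $X_1$, $X_2$ and $\Box+1$ form a coordinate system. Hence
\[
\V_R[\phi]\ls(|X_1\phi|^2+|X_2\phi|^2+|(\Box+1)\phi|^2)*\om_R.
\]
Together with $\rho_R\ls n/R$, this gives \eqref{eq:mor1}.

$\bullet$ \textbf{Proof of \eqref{eq:mor2}.} Replace $\mathsf T^{\cdot1}$ by the boost current $Z=(t\mathsf T^{\cdot1}-x_1\mathsf T^{\cdot0})/T$. This multiplies the determinant by $t/T\sim1$, which changes the integration by parts by $O(1/T)$.

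The bound $K\ls h$, the equation and (B1) give $\int_{\RR^*}|(D-\n)u_c|^2\ls Th$. The boost $t\pd_1+x_1\pd_t$ is tangent to the hyperboloids. Therefore
\[
\|\dv Z\|_1+T^{-1}\|Z^0\|_{L^1_{t,x}}\ls h^{1/2}+\m+R/T.
\]
The divergence of $\mathsf T^{\cdot0}$ has two parts. The part coming from the cutoff is $O(1/T)$ in $L^\infty_tL^1_x$, and the rest has mass $O(\m)$. Lemma \ref{lem:dc} now improves the right side of \eqref{eq:det} to $h^{1/2-\ep^2}$.
\end{proof}

\subsection{Quartic estimates}
Put $X_R[\psi_j]=\int_\RR\rho_R\V_R[\psi_j]$, for $1\le R\ls(T/N_j)^{1/\sigma}$. Let $M_j$ be the sum of $M(c,\RR)$ over the cells of type (iii) with dyadic size and center within $1.1R_0$ of $k_j$. By (B4) and Lemma \ref{lem:size},
\begin{equation}\label{eq:M}
M_j\ls1,\qquad\sum_{N_j\sim N,\ d(k_j,\theta)\ge2R_0}M_j\ls\m N^{-a}.
\end{equation}

\begin{lem}\label{lem:l4}
\begin{enumerate}
\item For separated $i,j$, $\int_\RR A_i^2A_j^2\ls M_iM_j/(k_i\cdot k_j)$.
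\item For $N_j\le T^{0.56}$, $X_R[\psi_j]\ls R^{-1}\big(M_j^2+\min(M_j,N_j^{-1})\mathsf F_j\big)$, where $\sum_j\mathsf F_j\ls\m$.
\item For bulk $j$, $X_R[\psi_j]\lap h^{1-5\ep/2}$.
\item Let $b,b'$ be separated cells of type (i) or (iii), with size $\nu\ge h^{1/1000}$. Then $\int_\RR A_b^2A_{b'}^2\ls\nu^{-4}h^{6/5}$.
\end{enumerate}
In (1) and (4), either factor may be translated by $O(T^{3/5})$.
\end{lem}
\begin{proof}
Part (1) is Lemma \ref{lem:bil}. For (2), expand $\psi_j=\sum u_i$ in \eqref{eq:null}. Separated pairs are handled by Lemma \ref{lem:bil}. Any other pair is obtained by applying multipliers to a single $u_c$, and is handled by \eqref{eq:mor1}.

For (3) and (4), fix $\mu_0\ge\m^{1/2}$. At each point $z$, make a Whitney decomposition of frequency space about $\n(z)$, using cells from fixed nets. There are $O(\log\frac1h)$ pieces, of three kinds.
\begin{itemize}
\item The \emph{central} piece lies in a cell of size $\sim\Lambda^2\mu_0$.
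\item The \emph{shell} pieces lie in cells of dyadic size $\mu\in[\mu_0,\delta]$. Their distance from $\n$ is $\sim\Lambda^2\mu$, or larger when $\mu\sim\delta$.
\item The \emph{off-shell} piece of scale $\mu$ lies within $O(\mu)$ of $\n$ and at distance $\gtrsim\mu$ from $\HH$.
\end{itemize}
Each cell occurs only in a tube, and the tubes of a given size have bounded overlap. By (B2) and Lemma \ref{lem:size},
\[
\sum_{\rm central}M\ls1,\qquad\sum_{{\rm shell,\ size\ }\mu}M\ls\m\mu^{-2}.
\]
By (B1), the off-shell piece has a majorant whose square has integral $O(\m\mu^{-2})$. Pointwise, the square of the central piece is $O(\mu_0^2)$, and the squares of the others are $O(\m)$.

For (3), take $\mu_0=h^{1/2-2\ep}$ and $\mu_1=h^{1/2-5\ep/2}$, and expand \eqref{eq:null}. The part of $\psi_j$ within $\mu_1$ of $\n$ contributes $\lap\mu_1h^{1/2}$, by \eqref{eq:mor2} at the scale $\max(R,1/\mu_1)$. In all remaining pairs, one piece has scale $\gtrsim\mu_1$. Their contributions are as follows.
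\begin{itemize}
\item Central and shell pieces give $\sum\mu_0\mu MM'\lap\m\mu_0/\mu_1$, by Lemma \ref{lem:bil}.
\item Two shell pieces give $(\sum\mu M)^2\lap\m^2/\mu_0^2$. We use Lemma \ref{lem:bil} if they are separated, and \eqref{eq:mor1} for a common cell otherwise.
\item Pairs containing an off-shell piece give $\lap\m\mu_0^2+\m^2/\mu_0^2$.
\end{itemize}
Each of these is $\lap h^{1-5\ep/2}$.

For (4), first consider the region where both centers are at distance $\ge\Lambda\nu/100$ from $\n$. There Lemma \ref{lem:bil} gives $\m^2\nu^{-4}$. Otherwise $\n$ is near one cell, say $b$, and so is far from $b'$. Decompose $u_b$ as above with $\mu_0=h^{1/4}$. The central and shell pieces give $\lap\nu^{-3}\mu_0\m$. The off-shell pieces give $\lap\mu_0^{-2}\m h$.
\end{proof}

\subsection{A gain at low amplitude}
\begin{lem}\label{lem:level}
There are absolute constants $c_0,C>0$ with the following property. Let $c,c'$ be separated cells of size $\mu$, of type (ii) or (iii), with $N_k,N_{k'}\le N$. Put $Q=N\mu^{-1}\log T$. Then, for $\alpha,\alpha'\ls1$,
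\[
|\{z\in\RR:A_c\ge\alpha,\ A_{c'}\ge\alpha'\}|\ls Q^C(\alpha\alpha')^{-2+c_0}.
\]
Either factor may be translated by $O(T^{3/5})$.
\end{lem}
\begin{proof}
Call the set $\mathsf E$, and put $\beta=\alpha\alpha'$. Lemma \ref{lem:bil} gives $|\mathsf E|\ls Q^C\beta^{-2}$, and trivially $|\mathsf E|\ls T^3$. So we may assume that $T^{-10}\le\beta\le Q^{-C_1}$, with $C_1$ large. All the rest frames involved are then equivalent up to factors $Q^C$.

Apply \eqref{eq:split} with $\nu$ a small multiple of $(\alpha\mu)^{10}$. By Lemma \ref{lem:size}(1), the part $\psi'$ is too small to account for $A_c\ge\alpha$. Hence $\mathcal B_\nu\gtrsim(\alpha/Q)^C$ on $\mathsf E$. Lemma \ref{lem:bil}, (B1) and (B3) give $|\mathsf E|\ls(Q/\alpha)^{C_0}$. This suffices if $\alpha\ge\beta^{1/C_0}$, where we take $C_0$ large. We may thus assume that $\alpha,\alpha'\le\beta^{1/C_0}$.

Let $\lambda$ be a small absolute power of $\beta$, and put $\nu=\lambda^{10}$ and $W=\nu^{-2}$. Decompose $u_c$ and $u_{c'}$ into cells of size $\nu$ and off-shell parts. Tile spacetime by cubes $\mathsf Q$ of side $W$. A piece of $u_c$ is \emph{significant} for $\mathsf Q$ if its majorant at scale $1/\nu$ exceeds $\nu^{10}\alpha$ somewhere on $10\mathsf Q$. It is then at least $\nu^C\alpha$ on all of $\mathsf Q$. We use the same definition for $u_{c'}$, with $\alpha'$.

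By (B1), the cubes with a significant off-shell part have total measure
\[
\ls\nu^{-C}\min(\alpha,\alpha')^{-2}\le\nu^{-C}\beta^{-2+2/C_0}.
\]
Any other cube meeting $\mathsf E$ has significant cells $b$ from $c$ and $b'$ from $c'$. Fix such a pair.

$\bullet$ \textbf{Broad cubes.} Suppose that a further significant cell $b''$ from $c$ satisfies $|\det(k_b,k_{b'},k_{b''})|\ge\lambda$. After a linear change of variables, the three currents satisfy the assumptions of Lemma \ref{lem:kak}. Here $D=T^C$ and $\eta=Q^C\nu\lambda^{-2}\le(\log D)^{-2}$. Use (B3) and sum over the triples. These cubes have total measure
\[
\ls\nu^{-C}(\alpha^2\alpha')^{-1}\le\nu^{-C}\beta^{-2+1/C_0}.
\]

$\bullet$ \textbf{Narrow cubes.} Otherwise, let $X$ be the direction orthogonal to $k_b$ and $k_{b'}$. The significant part of $u_c$ has frequencies with $|\zeta\cdot X|\le Q^C\lambda$. Bernstein's inequality along $X$ gives
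\[
\int_{|s|\le W}A_c(z+sX)^2ds\gtrsim Q^{-C}\lambda^{-1}\alpha^2,\qquad z\in\mathsf E\cap\mathsf Q.
\]
Put
\[
m_{\mathsf Q}=\int_{10\mathsf Q}\big(W^{-1}|J_c|+|\dv J_c|\big),
\]
and define $m_{\mathsf Q}'$ in the same way for $c'$. Cut both currents off to $10\mathsf Q$, integrate along $X$, and apply Lemma \ref{lem:dc}. We obtain
\[
|\mathsf E\cap\mathsf Q|\ls Q^C\lambda\,\beta^{-2}m_{\mathsf Q}m_{\mathsf Q}'.
\]
Moreover, $\sum m_{\mathsf Q}m_{\mathsf Q}'\ls Q^C$. For the product of the first terms, this is Lemma \ref{lem:bil} at scale $W$. For the rest, use $m_{\mathsf Q}+m'_{\mathsf Q}\ls Q^C$ and the bound on the total divergence.

Choosing the power in $\lambda$ small enough, and then $C_1$ large, completes the proof.
\end{proof}

Suppose that $\int(A_cA_{c'})^2\ls Y$. Summing $\beta^p\min(Y\beta^{-2},Q^C\beta^{-2+c_0})$ over dyadic levels gives, for $\gamma$ small enough,
\begin{equation}\label{eq:interp}
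\int_\RR(A_cA_{c'})^p\ls Q^{\ep^2}Y^{1-\ep^2}.
\end{equation}
This interpolation is the main source of the restriction $p>p_0$.

\subsection{The collision integral}
Let $\DD_{\ge N}$ be the part of $\DD$ with $N_i,N_j\ge N$.
\begin{prop}\label{prop:col}
On $\RR$, we have
\begin{gather}
\sum_j\int\s_j\lap\m',\qquad\sum_{N_j\sim N,\ d(k_j,\theta)\ge2R_0}\int\s_j\lap\m^{3/2}N^{-2a},\label{eq:c1}\\
\int(\DD^p+\DD^{p+1})\ls h^{1+\kappa},\qquad\int\DD_{\ge N}^p\lap\m N^{-2a},\label{eq:c2}\\
\sum_{N_i\le N'}\Big(\sum_{N_j\sim N}\int(A_iA_j)^p\Big)^{1/p}\lap\Big(\frac{\m N'}N\Big)^{1/2},\qquad N'\ll N.\label{eq:c3}
\end{gather}
\end{prop}
\begin{proof}
$\bullet$ \textbf{Separated interactions.} By the hyperbolic law of cosines, for $N_j\sim N$,
\begin{equation}\label{eq:hyp}
\sum_{N_i\sim N'}\frac1{k_i\cdot k_j}\ls\min\Big(\frac{N'}N,\frac N{N'}\Big),\qquad\sum_{N_i\sim N'}\frac1{\sqrt{k_i\cdot k_j}}\ls\sqrt{\frac{N'}N}\log(2NN').
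\end{equation}
The first bound, Lemma \ref{lem:l4}(1), \eqref{eq:M} and \eqref{eq:interp} give \eqref{eq:c3}.

Let $\DD_{N,N'}$ be a dyadic block of $\DD$. Schur's test with the second bound, and Lemma \ref{lem:l4}(4), give
\[
\int\DD_{N,N'}^p\lap\min\big(\m(NN')^{-a},\ (NN')^2h^{6/5}\big).
\]
Each block is bounded pointwise, by Lemma \ref{lem:size}. Taking the geometric mean with weight $a/4$ on the second term, and summing, we obtain \eqref{eq:c2}.

$\bullet$ \textbf{Reduction for $\s_j$.} We must estimate $\int|\psi_j|^{2p}\ell^{-\sigma}$. For $N_j\ge T^{0.55}$, the trivial bound $\ell\ge1$ and Lemma \ref{lem:size}(2) suffice.

Consider next the points where $\ell$ is determined by the distance to $\pd I$, or by the cap $(T/N_j)^{1/\sigma}$. In the bulk, they contribute $O(h^{p-1})$ by \eqref{eq:gn}. The indices in the second sum of \eqref{eq:c1} contribute $O((h/N)^p)$ by Lemma \ref{lem:size}(2).

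Let $\mathsf E$ be the set of remaining points with $\ell\sim R$ and $|\psi_j|\sim\alpha$. At such a point, $\rho_R\gtrsim\alpha^2$, and the ball of radius $2\ell$ is not coherent. Let $\zeta$ minimize $\V_R$. The local charge identity for $(D-\zeta)\psi_j$ bounds its squared $L^2$ norm on each time slice of that ball by a constant times
\[
\Xi=R^2\V_R+R^3\big(\V_R\cdot|F_j|^2*\om_R\big)^{1/2}.
\]
By Poincar\'e's inequality and the two-dimensional Bernstein inequality, $e^{-iz\cdot\zeta}\psi_j$ oscillates by $O(\sqrt{\Xi\log2R})$ on the ball. Hence $\alpha^2\ls\Xi\log2R$. Multiply by $\rho_R\ls N_j^{-1}R^{-2}$ and integrate:
\begin{equation}\label{eq:pay}
\alpha^4R^{-2}|\mathsf E|\ls\log2R\,\Big(X_R+\big(X_RN_j^{-1}\textstyle\int|F_j|^2\big)^{1/2}\Big).
\end{equation}

$\bullet$ \textbf{The gain at low amplitude.} We claim that
\begin{equation}\label{eq:crude}
|\mathsf E|\ls(N_jR\log T)^C\alpha^{-4+c}.
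\end{equation}
As before, we may assume that $T^{-10}\le\alpha\le(N_jR\log T)^{-C_1}$. Let $\nu$ be a small power of $\alpha$.

On $\mathsf E$, we have $\V_R\gtrsim R^{-4}\alpha^2$. Also $\V_R*\om_{1/\nu}\ls\V_{1/\nu}$. Thus the part of $\mathsf E$ where $\rho_{1/\nu}\ge\nu^{1/2}\alpha^2$ has measure
\[
\ls R^4\nu^{-1/2}\alpha^{-4}X_{1/\nu}\ls R^4\nu^{1/2}\alpha^{-4}.
\]
On the rest of $\mathsf E$, \eqref{eq:split} forces $\mathcal B_\nu\gtrsim\nu^7\alpha$. There Lemma \ref{lem:level} and (B1) apply. This proves \eqref{eq:crude}.

Now interpolate \eqref{eq:pay} with \eqref{eq:crude}, as in \eqref{eq:interp}, and sum in $\alpha$. Lemma \ref{lem:l4}(2) supplies a negative power of $R$, so we may also sum in $R$. In the bulk, Lemma \ref{lem:l4}(3) gives $(h^{1-5\ep/2}\m)^{1/2}=\m'$. For the other indices, Lemma \ref{lem:l4}(2) and \eqref{eq:M} give $\m^{3/2}N^{-2a}$.
\end{proof}

Let $\Sigma_{\rm out}$ be the sum of $A_j$ over $d(k_j,\theta)\ge2R_0$. Note that $\Sigma^2\ls\max_jA_j^2+\DD$. Proposition \ref{prop:col} and \eqref{eq:coh2} imply
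\begin{equation}\label{eq:L6}
\int(\EE^p+\Sigma^{2p+2})\lap\m',\qquad\int\Sigma_{\rm out}^{2p+2}\ls h^{1+\kappa}.
\end{equation}

\section{Proof of Proposition \ref{prop:main}}\label{s:close}
\subsection{Closing the bootstrap}
\

$\bullet$ \textbf{Improvement of (B1).} Apply the Gagliardo--Nirenberg inequality to $(|u|-h^{1/4})_+$ on each hyperboloid. This gives
\begin{equation}\label{eq:large}
\int_{|u|\ge2h^{1/4}}1_I|u|^{2p+2}\ls h^{p/2}\int1_I|u|^{2p+2}.
\end{equation}
On the complementary set, $|u|^{2p+2}\ls\Sigma^{2p+2}+h^{p/2}|r|^2$. By \eqref{eq:L6} and Lemma \ref{lem:size}(3),
\begin{equation}\label{eq:f}
\int\big(|1_If(u)|^2+|r|^2\big)\lap\m'.
\end{equation}
Since $|f(u)-f(v)|\ls(|u|+\Sigma)^p|r|$, H\"older's inequality also gives
\begin{equation}\label{eq:rem}
\int1_I|f(u)-f(v)||\varphi|\lap(\m')^{\frac{2p+1}{2p+2}}\|\varphi\|_{2p+2}.
\end{equation}

$\bullet$ \textbf{Improvement of (B2) and (B3).} The first two terms of \eqref{eq:src} are controlled by \eqref{eq:c1}, \eqref{eq:coh2} and \eqref{eq:f}.

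Put $\widetilde B=B_j*\om_{1/\mu}$. Then
\[
S_c'\ls\big((|e_j|+1_I|f(u)-f(v)|)\widetilde B\big)*\om_c.
\]
This majorant depends only on $j$ and $\mu$, up to constants. Its second part is handled by \eqref{eq:rem}.

For the first part, note that $\widetilde B\ls B_j+d_j+\E_\mu$ and $\Sigma\ls A_j^*+S_j$. By \eqref{eq:far2},
\[
|e_j|\widetilde B\lap|e_j|B_j+\EE^{p-1}\big(A_j^*(d_j+\E_\mu)+S_j\widetilde B\big).
\]
By \eqref{eq:coh2}, $\int(A_j^*(d_j+\E_\mu))^p\ls\mu^{-2}\int\s_j$. The product $S_j\widetilde B$ is an average of translated separated interactions, so it satisfies \eqref{eq:c2}. Together with \eqref{eq:far1}, this bounds the integral of the majorant by $\lap\mu^{-2}\m'$.

$\bullet$ \textbf{Improvement of (B4).} For bounded $N$, the previous step applies. For $N>T^{3/5}$, use Lemma \ref{lem:size}(2). In the remaining range, the first two terms of \eqref{eq:src} sum to $\lap\m^{5/4}N^{-2a}$.

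By duality, it remains to estimate
\[
\mathcal I=\Big|\sum_{N_j\sim N}\int\big(e_j+1_I(f(u)-f(v))\big)\bar\varphi_j\Big|,
\]
where $|\varphi_j|\ls B_j$ and $\varphi_j$ has frequencies near $k_j$. Put $\varphi=\sum\varphi_j$. By \eqref{eq:far1}, \eqref{eq:c2}, \eqref{eq:L6} and \eqref{eq:rem},
\[
\mathcal I\ls h^{1+\kappa/7}.
\]
It suffices to prove in addition that
\begin{equation}\label{eq:wt}
\mathcal I\lap\m N^{-3a/2},
\end{equation}
because a geometric mean of these two bounds improves (B4).

In the frame of any $k_i$, the unit neighborhoods of the spectra of the $\varphi_j$ have bounded overlap. Local $L^2$ orthogonality therefore gives
\begin{equation}\label{eq:orth}
\int(A_i|\varphi|)^q\ls\sum_j\int(A_iB_j)^q,\qquad q\in\{p,2\},
\end{equation}
and the same holds for partial sums of $\varphi$.

We first treat the terms $e_j$. Let $\Sigma_-$ be the sum of $A_i$ over $N_i\le N^{0.9}$. On the set where $\Sigma\le2\Sigma_-$, \eqref{eq:far2} gives
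\[
\Big|\sum e_j\bar\varphi_j\Big|\lap\EE^{p-1}\Sigma_-|\varphi|+\Sigma_-^p\sum_{N_j\sim N}A_j^2.
\]
By \eqref{eq:orth} and \eqref{eq:c3}, its integral is $\lap\m N^{-1/20}$.

On the complementary set, the frequencies above $N^{0.9}$ dominate. There
\[
\EE\ls\DD_{\ge N^{0.8}}+\max_{N_j\ge N^{0.9}}A_j\sum_{N_i\le2N^{0.8}}A_i+\sup_{N_i\ge N^{0.8}}D_i.
\]
Hence \eqref{eq:far1} and Proposition \ref{prop:col} give $\lap\m N^{-1.6a}$.

For the last part of $\mathcal I$, let $\varphi^{(j)}$ be the sum of the $\varphi_i$ with $k_i\cdot k_j\ge N^{1/20}$. Then
\[
|\varphi|^2\ls\sum_jB_j|\varphi^{(j)}|+N^{1/20}\sum_jB_j^2.
\]
The first sum is bounded pointwise. The restriction $k_i\cdot k_j\ge N^{1/20}$ improves the first bound in \eqref{eq:hyp} to $N^{-1/40}$. So \eqref{eq:orth} and Lemma \ref{lem:l4}(1) show that the square of this sum has integral $O(\m N^{-1/40})$.

For the second sum, $\sum B_j^2\ls N^{-1}$. Together with \eqref{eq:coh2} and Lemma \ref{lem:l4}(1), this gives $\int(\sum B_j^2)^{p+1}\ls\m N^{-1/2}$.

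Thus $\int|\varphi|^{2p+2}\ls\m N^{-1/40}$, and \eqref{eq:rem} completes the proof of \eqref{eq:wt}.

This closes the bootstrap. Summing (B1) over $\theta$ proves the first estimate of Proposition \ref{prop:main}.

\subsection{The increment of the particle number}
Apply Lemma \ref{lem:hil}, with $1_Ig$ in place of $g$. The kernel $\mathsf m$ is odd. After symmetrization, its contribution involves only differences of $\chi$ and $\Omega$, and is $O(h^p)$ by \eqref{eq:gn}. The error term in that lemma contributes $O((\m h/T)^{1/2})$.

Insert a partition of unity $\chi_\theta(\n)$, and write $\tilde\chi=\chi\chi_\theta$. It remains to prove that
\begin{equation}\label{eq:Y}
\Big|\int\tilde\chi\,f(u)\,\tau^{-1}\mathcal H(\tau u)\,dz\Big|\ls h^{1+\ep}.
\end{equation}
Along each ray, $\tau u_j$ has frequencies larger than $\frac12$. Therefore $\tau^{-1}\mathcal H(\tau v)=v^\perp:=-2\im\psi$. The integrand in \eqref{eq:Y} is $\tilde\chi$ times
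\begin{equation}\label{eq:three}
2\im(\tilde f(\psi)\bar\psi)+(f(u)-f(v))v^\perp+f(u)\tau^{-1}\mathcal H(\tau r).
\end{equation}
The first harmonic has dropped out, since $f_1(\psi)\bar\psi$ is real.

$\bullet$ \textbf{The first term, outside the bulk.} Expand $\bar\psi=\sum\bar u_j$. The indices with $N_j>T^{3/5}$ contribute $O((\m h)^{1/2}T^{-1/10})$, by \eqref{eq:L6} and Lemma \ref{lem:size}(2).

For the other indices outside the bulk, replace $\chi$ by $\beta(\tau/T)1_I$. The difference is supported where $\mathrm{dist}(\tau,\pd I)\le2h^{-\ep}$. On that set,
\[
\int\Sigma^{2p+2}\ls h^{1+\kappa},\qquad\int\Big|\sum_{j\notin\rm bulk}u_j\Big|^2\ls h^{1-\ep},
\]
so the error is acceptable. Now apply Lemma \ref{lem:far} with $\Phi=\tilde f$. By Proposition \ref{prop:col}, these indices contribute $O(h^{1+\kappa/3})$.

$\bullet$ \textbf{The first term, in the bulk.} Apply Lemma \ref{lem:far} with $\varphi=\tilde\chi u_j$, which has the required spectrum up to negligible errors. The term $\DD\EE^{p-1}$ is acceptable. We need a better bound only for the part $\tilde f(\psi_j)$.

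On the support of $\chi$, the factor $1_I$ plays no role. We may thus expand about any plane wave with frequency near $k_j$. Let $d^\circ\le d_j$ be the distance from $\psi_j$ to the best such wave, in $L^1(\om_j(\cdot-z))$. We must estimate $\int(d^\circ)^{p+1}A_j^*$.

Let $\nu=h^{1/1000}$ and $\mathcal A=|\psi_j|*\om_{1/\nu}$. Where $\mathcal B_\nu\ge\nu^8\mathcal A$, we have $A_j^*\ls\nu^{-11}\mathcal B_\nu$. By Lemma \ref{lem:l4}(4), \eqref{eq:interp} and (B1), this set contributes $\lap\nu^{-60}h^{6/5}$.

Elsewhere, \eqref{eq:split} gives $d^\circ\ls\nu\mathcal A$ and $A_j^*\ls\mathcal A$. Since $\mathcal A\ls|\psi_j|+\E_\nu$,
\[
(d^\circ)^{p+1}A_j^*\ls\nu^{p-1}\big(|\psi_j|^pd_j^2+\nu^2\E_\nu^{p+2}\big).
\]
By \eqref{eq:coh2}, this contributes $O(\nu^{p-1}\m)$. Both bounds are $O(h^{1+\ep})$.

$\bullet$ \textbf{The last two terms of \eqref{eq:three}.} Put $v_0=2\re\psi_*$ and $v_0^\perp=-2\im\psi_*$. By \eqref{eq:L6}, \eqref{eq:large}, \eqref{eq:f} and $|\psi_*|\ls h^{1/3}$,
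\begin{equation}\label{eq:v0}
\|1_I(f(u)-f(v_0))\|_2\ls h^{1/2+\kappa/7}.
\end{equation}
The same bounds and Taylor's formula allow us to replace these two terms by
\[
f'(v_0)v_0^\perp\,r+f(v_0)\mathcal Hr,
\]
with an integrated error $O(h^{1+\kappa/8})$.

The coefficients $f(v_0)$ and $f'(v_0)v_0^\perp$ have spacetime $H^1$ norm $O(\m^{1/2})$. We may therefore restrict $r$ to frequencies below $\nu^{-1}$, at a cost $O(\nu\m)$. There
\[
r=-\mathsf p(D)(1_If(u)),
\]
where $\mathsf p$ is real, even and bounded, with kernel $O(\nu^{-6}\om_{1/\nu})$.

Use \eqref{eq:v0} once more, remove $1_I$, and freeze the direction $\n$ in $\mathcal H$. Layers of width $\nu^{-2}$ about $\pd I$ cost only $O(\nu^{-50}h^{2p/3})$. We arrive at
\[
\int\tilde\chi\,\mathcal N[\psi_*],\qquad\mathcal N[\psi_*]=f'(v_0)v_0^\perp\,\mathsf p(D)f(v_0)+f(v_0)\,\mathcal H\mathsf p(D)f(v_0).
\]

If $\psi_*$ is a plane wave, then $\mathcal N[\psi_*]$ is an odd periodic function of its phase. In that case $\mathcal N[\psi_*]*\om=0$. In general, we replace $\tilde\chi$ by $\tilde\chi*\om$, and compare $\psi_*$ near each point $z$ with $\psi_*(z)e^{iy\cdot\xi(z)}$. This leaves
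\[
\nu^{-10}\iint(|\psi_*(z)|+|\psi_*(z+y)|)^{2p+1}\Delta_y(z)\,\om_{1/\nu}(y)\,dy\,dz.
\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem:coh}, it is
\[
\ls\nu^{-50}\|\psi_*\|_\infty^{p-1}\,\m\ls h^{1+\ep}.
\]
This proves \eqref{eq:Y}, and hence Proposition \ref{prop:main} and Theorem \ref{thm:main}. \qed

\end{document}
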